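\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\renewcommand{\subsection}[1]{\par\medskip\noindent\refstepcounter{subsection}{\bf (\arabic{section}\alph{subsection}) #1.}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{example}[theorem]{Example}

\newcommand{\bC}{\mathbb C}
\newcommand{\bK}{\mathbb K}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\SH}{\mathit{SH}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\lbr}{[\![}
\newcommand{\rbr}{]\!]}

\title{Disjoinable Lagrangian submanifolds with and without dilations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Seidel bounded the number of pairwise disjoinable Lagrangian homology spheres, and of Lagrangians with odd semi-characteristic, in a Liouville manifold with a dilation. We prove his bounds whenever the image of the BV operator generates the unit ideal. We then show that the second bound is false without some such hypothesis: one Weinstein manifold contains arbitrarily many disjoint exact copies of $S^3\times\bC P^2$. The construction also yields disjoinable Lagrangian three-spheres with linearly dependent homology classes, and a null-homologous closed exact Lagrangian submanifold of a Weinstein manifold.
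\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Can a Liouville manifold $M^{2n}$ of finite type contain arbitrarily many disjoint closed exact Lagrangian submanifolds? If their Euler characteristics are nonzero, the intersection form says no. For odd $n$ it gives no information. Nevertheless, there is a reason to expect a bound in the Weinstein case. If $M$ is built from a neighbourhood of disjoint closed oriented Lagrangians by attaching Weinstein handles, their homology classes are linearly independent, because no handle has index greater than $n$. Eliashberg, Ganatra and Lazarev \cite{egl} call a Lagrangian with such a presentation \emph{regular}, and ask whether all exact Lagrangians are regular. A related folklore conjecture says that a closed oriented exact Lagrangian of Maslov class zero has primitive homology class; see \cite[Section 5]{eliashberg} and \cite[Conjecture 1.1]{li}.

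\subsection{Bounds from dilations}
Fix a field $\bK$ and an odd number $n>1$. We call a closed connected $n$-manifold $L$ \emph{admissible} if one of the following holds:
\begin{itemize}
\item[(S)] $L$ is a $\bK$-homology sphere and is \emph{Spin};
\item[(K)] $\mathrm{char}(\bK)=2$, $H^1(L;\bK)=0$, and the Kervaire semi-characteristic $\chi_{1/2}(L)=\sum_{i<n/2}\dim H^i(L;\bK)$ is odd.
\end{itemize}
Two Lagrangians are \emph{disjoinable} if a Hamiltonian isotopy moves one off the other. Write $\Delta$ for the BV operator on symplectic cohomology with coefficients in $\bK$. A \emph{dilation} \cite{ss} is a class $b\in\SH^1(M)$ with $\Delta b=1$.

\begin{theorem}[{Seidel \cite[Theorems 1.4 and 1.5]{seidel}}]\label{th:seidel}
Let $M^{2n}$ be a finite type Liouville manifold with trivialized canonical bundle. If $M$ has a dilation, then collections of pairwise disjoinable admissible Lagrangian submanifolds of $M$ have bounded size.
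\end{theorem}

For sufficiently stabilized Milnor fibres, Seidel also proves that such collections of rational homology spheres are linearly independent in $H_n(M;\bQ)$ \cite[Theorem 1.6]{seidel}.

\subsection{Subsequent work}
Ganatra and Pomerleano \cite{gp} extended Seidel's method to \emph{quasi-dilations}, for which $\Delta b$ need only be invertible, and applied it to conic bundles. Li \cite{li} introduced the $S^1$-equivariant notion of a cyclic dilation, and used it to prove that a single Lagrangian sphere is homologically essential in further examples. In the other direction, Keating, Smith and Wemyss \cite[Proposition 6.11]{ksw} found a closed symplectic six-manifold with infinitely many disjoint Lagrangian spheres. Their construction uses irrational flux, which is not available in an exact manifold.

\subsection{New results}
The first result weakens the hypothesis of Theorem \ref{th:seidel}. Here $\HF^*(\mu)$ is Hamiltonian Floer cohomology with slope $\mu$ at infinity, which is finite-dimensional.

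\begin{theorem}\label{th:ideal}
Theorem \ref{th:seidel} holds under the assumption that $\Delta(\SH^1(M))$ generates the unit ideal of $\SH^0(M)$. If finitely many classes in $\Delta(\SH^1(M))$ generate that ideal, and they come from $\Delta(\HF^1(2\mu))$, then $2\dim\HF^n(\mu)$ is a bound.
\end{theorem}

This assumption holds for some manifolds that have neither a quasi-dilation nor a cyclic dilation (Example \ref{ex:flat}). The statement one would really like has no assumption on $\SH^*(M)$ at all. Our main result is that this statement is false.

\begin{theorem}\label{th:unbounded}
There is a six-dimensional finite type Weinstein manifold $M$, with $c_1(M)=0$, that has the following property. For every closed connected manifold $B$ of positive dimension and every $r$, the product $M\times T^*B$ contains $r$ pairwise disjoint exact Lagrangian submanifolds diffeomorphic to $S^3\times B$.
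\end{theorem}

The manifold $S^3\times\bC P^{2j}$ is simply connected and has $\chi_{1/2}=2j+1$, so it satisfies (K). Hence, without the dilation, Theorem \ref{th:seidel} fails for all $n=7,11,15,\dots$. Admissibility cannot be dropped either: $M\times T^*S^4$ has a dilation \cite[Section 2]{seidel}, and it contains arbitrarily many disjoint copies of $S^3\times S^4$.

For spheres, we show that linear independence fails, as does any bound linear in the number of handles.

\begin{theorem}\label{th:spheres}
There are six-dimensional Weinstein manifolds $X_k$, with $c_1=0$ and $O(k^2)$ handles, such that $X_k$ contains $k^3$ pairwise disjoinable Lagrangian spheres.
\end{theorem}

\begin{theorem}\label{th:null}
There is a finite type Weinstein manifold, with $2c_1=0$, that contains a closed simply connected Lagrangian submanifold whose integral homology class is zero.
\end{theorem}

This Lagrangian is exact and has Maslov class zero. It therefore disproves the primitivity conjecture, and it is not regular.

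One case remains unsettled. We do not know whether a \emph{fixed} Liouville manifold can contain arbitrarily many disjoinable Lagrangians of type (S).

\subsection{Contents}
Section \ref{sec:background} recalls the Floer theory needed for Theorem \ref{th:ideal}, and describes a way of gluing cotangent bundles. Section \ref{sec:main} proves all four theorems, assuming the existence of one particular configuration of three-spheres. That configuration is built in Section \ref{sec:triangles}, and its remaining properties are checked in Section \ref{sec:technical}. Section \ref{sec:analogies} discusses related constructions. The proofs of Theorems \ref{th:unbounded}--\ref{th:null} use no Floer theory.

\section{Background}\label{sec:background}

\subsection{Floer cohomology}
Let $M$ be a finite type Liouville manifold with trivialized canonical bundle. Consider closed connected Lagrangians $L$ with $H^1(L;\bK)=0$, which are \emph{Spin} unless $\mathrm{char}(\bK)=2$. They are exact and can be graded. The closed-open map gives a unital ring homomorphism $\mathrm{ev}_L:\SH^0(M)\to H^0(L;\bK)=\bK$; see \cite{ritter}.

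\begin{theorem}[\cite{seidel,ss}]\label{th:cardy}
Let $b\in\HF^1(2\mu)$ be any class, where $\mu>0$ and neither $\mu$ nor $2\mu$ is a Reeb period. There is a vector space $\tilde H^n$ of dimension at most $2\dim\HF^n(\mu)$, with a bilinear form $I$. After choosing an equivariant structure on each $L$, there are classes $\lbr L\rbr\in\tilde H^n$ and degree zero endomorphisms $\Phi_{L_0,L_1}$ of $\HF^*(L_0,L_1)$, such that:
\begin{itemize}
\item[(i)] $I(\lbr L_0\rbr,\lbr L_1\rbr)=(-1)^{n(n+1)/2}\,\mathrm{Str}(\Phi_{L_0,L_1})$;
\item[(ii)] $\Phi_{L,L}$ is a derivation of $\HF^*(L,L)=H^*(L;\bK)$;
\item[(iii)] $\Phi_{L,L}$ acts on $H^n(L;\bK)$ by the scalar $\mathrm{ev}_L(\Delta b)$.
\end{itemize}
\end{theorem}

The dimension bound, (i) and (ii) are (3.1), Theorem 3.9 and Lemma 3.5 of \cite{seidel}. Part (iii) is usually stated for dilations, but the identities in \cite[Section 2]{ss} give it for any $b$. Indeed, in the notation used there, the equivariant structure is a cochain $c$ with $\mu^1(c)=\phi^0_L(b)$, and $\Phi(a)=\phi^1(b,a)-\mu^2(c,a)+\mu^2(a,c)$. For a cocycle $a$ of degree $n$, the equations satisfied by the homotopies $k_L^\vee$ and $h_{L,L}^\vee$ read
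\begin{align*}
e_L^\vee(\phi^1(b,a))&=\phi_L^{0,\vee}(\delta b,a)+h_{L,L}^\vee(\mu^1(c),a),\\
h_{L,L}^\vee(\mu^1(c),a)&=e_L^\vee\big(\mu^2(c,a)-\mu^2(a,c)\big).
\end{align*}
So $e_L^\vee(\Phi(a))=\phi_L^{0,\vee}(\delta b,a)$, which is (iii).

\subsection{Gluing cotangent bundles}

\begin{setup}\label{setup}
A \emph{system of sheets} consists of countably many closed $n$-manifolds $Q_s$, together with the following data.
\begin{itemize}
\item Open subsets $U_{st}\subset Q_s$ and diffeomorphisms $U_{st}\cong U_{ts}$, with $U_{ss}=Q_s$, which define an equivalence relation on $\bigsqcup Q_s$.
\item Smooth functions $F_{st}$ on $U_{st}$, satisfying $F_{st}+F_{tu}=F_{su}$ on common domains. We require that $|dF_{st}|\to\infty$ along any sequence in $U_{st}$ that converges to a point of $Q_s\setminus U_{st}$.
\end{itemize}
Glue the cotangent bundles $T^*Q_s$ over the $U_{st}$ by the fibrewise translations $p_t=p_s+dF_{st}$. The last requirement makes the graphs of the gluing maps closed, so the result is a Hausdorff symplectic manifold $X$. We call the open subsets $T^*Q_s\subset X$ \emph{charts}, and their zero-sections $L_s$.
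\end{setup}

\begin{definition}
The system is \emph{separable} if, for all $s\neq t$, there is an $f\in C^\infty(Q_s)$ such that $F_{st}+f$ has no critical points on $U_{st}$.
\end{definition}

In that case the graph of $df$ is disjoint from $L_t$, so the $L_s$ are pairwise disjoinable. The $r$-fold product of a system has sheets $Q_{s_1}\times\cdots\times Q_{s_r}$, and its transition functions are sums; it defines $X^r$. It is separable if the original system is, since one can pull back $f$ from a factor in which the two indices differ.

\subsection{Weinstein manifolds}
By a Weinstein manifold we mean a complete Liouville manifold whose Liouville field is gradient-like for an exhausting Morse function with finitely many critical points \cite{ce}. This class is closed under products. A Weinstein manifold of dimension $2n$ is homotopy equivalent to an $n$-dimensional complex with one cell for each critical point. In particular, its $H_n$ is torsion-free.

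\section{The main argument}\label{sec:main}

\subsection{The bound}

\begin{proof}[Proof of Theorem \ref{th:ideal}]
Write $1=\sum_k a_k\,\Delta b_k$ in $\SH^0(M)$, where the finitely many $b_k$ lie in $\HF^1(2\mu)$. Let $L_1,\dots,L_r$ be admissible and pairwise disjoinable. Since $\mathrm{ev}_{L_i}$ is a unital ring homomorphism, for each $i$ some $\mathrm{ev}_{L_i}(\Delta b_k)$ is nonzero. Extending the field changes no dimensions, so we may assume that $\bK$ is infinite. There is then a linear combination $b$ of the $b_k$ such that $c_i=\mathrm{ev}_{L_i}(\Delta b)\neq0$ for all $i$.

Apply Theorem \ref{th:cardy} to $b$, and let $\Phi^j$ be the degree $j$ part of $\Phi_{L_i,L_i}$. In case (S) we have $\Phi^0=0$ and $\Phi^n=c_i$, so the supertrace is $-c_i$. In case (K), the derivation property and Poincar\'e duality give
\[
\mathrm{Tr}\,\Phi^j+\mathrm{Tr}\,\Phi^{n-j}=c_i\dim H^j(L_i;\bK),
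\]
so the supertrace is $c_i\chi_{1/2}(L_i)=c_i$. For $i\ne j$ we have $\HF^*(L_i,L_j)=0$. The matrix $I(\lbr L_i\rbr,\lbr L_j\rbr)$ is therefore diagonal and invertible, and $r\le\dim\tilde H^n$.
\end{proof}

\begin{example}\label{ex:flat}
Let $\mathrm{char}(\bK)=0$, and let $Q$ be the flat Hantzsche--Wendt three-manifold. Its holonomy group $G=(\bZ/2)^2$ acts on the translation lattice $A=\bZ^3$ by diagonal sign matrices of determinant $1$. As BV algebras, $\SH^*(T^*Q)\cong H_{3-*}(\mathcal LQ)$ \cite{abouzaid}.

The component of $\mathcal LQ$ belonging to $a\in\pi_1(Q)$ is a classifying space for the centralizer $C_a$. It has $H_3\neq0$ exactly when $a\in A$, and $\SH^0=\bK[A]^G$. On that component $\Delta$ is the Pontryagin product with $[a]\in H_1(C_a;\bK)$, which is nonzero for $a\in A\setminus\{0\}$. So $\Delta(\SH^1)$ is spanned by the sums over nonzero $G$-orbits. If $z$ is a coordinate monomial, it contains $z+z^{-1}$ and $z^2+z^{-2}$, and hence it generates the unit ideal.

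The only units of $\bK[A]^G$ are the constants. They belong to the component of contractible loops, where the circle action is homotopically trivial. Thus there is no quasi-dilation and no cyclic dilation.
\end{example}

\subsection{A periodic configuration of spheres}
The other three theorems rest on the following statement, which is proved in Sections \ref{sec:triangles} and \ref{sec:technical}.

\begin{proposition}\label{prop:main}
There is a separable system of sheets $Q_s\cong S^3$, indexed by the $s\in\bZ^3$ with $s_1+s_2+s_3\ge1$, with the following properties.
\begin{itemize}
\item[(i)] $\bZ^2$ acts on the system, changing indices by $m\cdot s=s+(m_1,m_2,-m_1-m_2)$. There are smooth maps $x:Q_s\to\bR^2$ which agree on overlaps and intertwine this action with translations.
\item[(ii)] The glued manifold $X$ has an invariant Liouville form, equal to $p\,dq$ plus an exact form in each chart. With this form, $M=X/\bZ^2$ is Weinstein and has $c_1=0$.
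\item[(iii)] The union $X_k$ of the charts with $s\in\{1,\dots,k\}^3$ is Weinstein, with $O(k^2)$ critical points.
\end{itemize}
\end{proposition}

By (i), the action on $X$ is free and proper, and each sheet overlaps only finitely many translates of any given sheet.

\begin{proof}[Proof of Theorem \ref{th:spheres}]
The $k^3$ zero-sections in $X_k$ are pairwise disjoinable.
\end{proof}

\subsection{From pairwise to simultaneous disjointness}
After multiplying by a closed manifold $B$, one can carry out the disjoining of different pairs over different points of $B$.

\begin{lemma}\label{lem:spread}
Let a group $\Gamma$ act on a separable system. Let $s_1,\dots,s_r$ be indices in distinct free orbits, and suppose that the set $S$ of those $g\in\Gamma$ for which some $U_{s_i,gs_j}$ is nonempty is finite. Let $\Gamma$ also act on a closed connected manifold $B$ of positive dimension. Assume that at each fixed point of an element $g\neq e$, its derivative does not have eigenvalue $1$.

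Then there are functions $G_i$ on $Q_{s_i}\times B$ such that the graphs of the $dG_i$ in $X\times T^*B$, together with all their translates under the diagonal action, are pairwise disjoint.
\end{lemma}

\begin{proof}
We need
\begin{equation}\label{eq:difference}
F_{s_i,gs_j}+G_i-G_j\circ g^{-1}
\end{equation}
to have no critical points on $U_{s_i,gs_j}\times B$, whenever $g\in S$ and $(j,g)\neq(i,e)$. Note that $S=S^{-1}$ and $e\in S$. Let $P\subset B$ be the finite set of fixed points of nontrivial elements of $S\cdot S$.

Given functions $w_1,\dots,w_r$ on $B$, put $w_{ijg}=w_i-w_j\circ g^{-1}$ for triples $(i,j,g)$ as above. For generic $w_i$:
\begin{itemize}
\item[(a)] each $w_{ijg}$ is Morse, with no critical point in $P$;
\item[(b)] for fixed $i$, no two of the $w_{ijg}$ have a common critical point.
\end{itemize}
Indeed, for $y\in P$, the equation $dw_{ijg}(y)=0$ is a nontrivial linear condition; when $i=j$ and $gy=y$, this uses the eigenvalue assumption. For $y\notin P$, the points $g^{-1}y$ with $g\in S$ are distinct, so the jets of the $w_j\circ g^{-1}$ at $y$ can be varied independently. Multijet transversality now gives (a). It also gives (b), since a common critical point imposes $2\dim B$ conditions.

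Call $(i,y)$ \emph{special} if $y$ is a critical point of some $w_{ijg}$. By (b), the pair $(j,g)$ is then unique. Since $w_{jig^{-1}}=-w_{ijg}\circ g$, the map $(i,y)\mapsto(j,g^{-1}y)$ is an involution of the finite set of special pairs. By (a), it has no fixed points. Select one pair from each orbit.

For a selected $(i,y)$, take $f\in C^\infty(Q_{s_i})$ such that $F_{s_i,gs_j}+f$ has no critical points. Multiply $f$ by a bump function on $B$ which equals $1$ near $y$ and is supported in a small ball around $y$. Let $f_i$ be the sum of these products over the selected pairs with first entry $i$. The balls can be taken disjoint and so small that $f_i$ vanishes near $Q_{s_i}\times\{y'\}$ for every unselected special pair $(i,y')$. Set $G_i=Cw_i+f_i$.

Consider \eqref{eq:difference} near a critical point $y$ of $w_{ijg}$. If $(i,y)$ is selected, the function is $F_{s_i,gs_j}+f+Cw_{ijg}$, and its derivative along $U_{s_i,gs_j}$ is nowhere zero. If $(i,y)$ is not selected, apply $g^{-1}$ and argue in the same way. These neighbourhoods do not depend on $C$. Outside them, the derivative along $B$ is nonzero for large $C$, because $F_{s_i,gs_j}$ is constant along $B$ and the derivatives of the $f_i$ are bounded.
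\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Theorem \ref{th:unbounded}]
Let $\psi^t$ be the gradient flow of a Morse function on $B$, and let $m\in\bZ^2$ act on $B$ by $\psi^{m_1+\sqrt2\,m_2}$. Lemma \ref{lem:spread} applies to the indices $s_i=(0,0,i)$, $1\le i\le r$. Now change coordinates on every $Q_s\times B$ by
\[
(q,y)\longmapsto\big(q,\ \psi^{-x_1(q)-\sqrt2\,x_2(q)}(y)\big).
\]
These diffeomorphisms preserve the functions $F_{st}$, so their cotangent lifts define a symplectomorphism of $X\times T^*B$. It turns the diagonal action into the action on $X$ alone, and it takes graphs of exact forms to graphs of exact forms. The $r$ graphs therefore project to disjoint embedded exact Lagrangians in $M\times T^*B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:null}]
For large $k$, the manifold $X_k$ contains zero-sections $L_1,\dots,L_r$ whose classes in $H_3(X_k;\bQ)$ are linearly dependent. Let the symmetric group $\mathfrak S_r$ permute the factors of $X_k^r$. Let it act on $B=SU(r+1)$ by left translation, through $\mathfrak S_r\subset U(r)\subset SU(r+1)$. The quotient
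\[
W=(X_k^r\times T^*B)/\mathfrak S_r
\]
is Weinstein: use on $T^*B$ the structure pulled back from $T^*(B/\mathfrak S_r)$. The cotangent fibres of the charts define a Lagrangian distribution on $W$, so $2c_1(W)=0$.

The sheet $L_1\times\cdots\times L_r$ of the product system has trivial stabilizer. Lemma \ref{lem:spread} gives a graph over $L_1\times\cdots\times L_r\times B$ which is disjoint from its translates. It projects to an embedded Lagrangian $L\subset W$ diffeomorphic to $(S^3)^r\times SU(r+1)$.

The action on $H_*(B)$ is trivial, and the $[L_i]$ have odd degree. Hence the transfer of $[L]$ to the covering space $X_k^r\times T^*B$ is
\[
\sum_{\sigma\in\mathfrak S_r}\mathrm{sgn}(\sigma)\,[L_{\sigma(1)}]\times\cdots\times[L_{\sigma(r)}]\times[B].
\]
This vanishes rationally, because $[L_1]\wedge\cdots\wedge[L_r]=0$. So $[L]$ is torsion. The middle homology of $W$ is torsion-free, so $[L]=0$.
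\end{proof}

\section{Spheres over triangles}\label{sec:triangles}

\subsection{The sheets}
On $\bR^2$, take the affine functions
\[
\ell_1=x_1,\qquad \ell_2=x_2,\qquad \ell_3=\tfrac12-x_1-x_2 .
\]
The conditions $\ell_j\in\bZ$ define three families of lines. Where two lines cross, the remaining function takes a value in $\frac12+\bZ$, so there are no triple points.

Put $\delta=1/100$. Choose a smooth convex function $\beta\ge0$ on $\bR$ that vanishes on $(-\infty,2\delta]$ and has $\beta(3\delta)>1$. For $s_1+s_2+s_3\geq 1$, define
\[
Q_s=\Big\{(x,z)\in\bR^2\times\bC\;:\;|z|^2+\textstyle\sum_j\beta(\ell_j(x)-s_j)=1\Big\}.
\]
This is the smooth boundary of a compact convex body, so it is a three-sphere. Over the triangle $T_s=\{\ell_j\le s_j\text{ for all }j\}$ it is $T_s\times S^1$; we write $z=e^{i\theta}$ there. Just beyond the $j$-th side of $T_s$, the circle is filled in by a disc. We call that part of $Q_s$ the $j$-th \emph{cap}. Translations of $x$ give the action in Proposition \ref{prop:main}(i).

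Given $s$ and $t$, put $J=\{j:s_j\neq t_j\}$ and $m_j=\min(s_j,t_j)$. Define
\[
U_{st}=\{(x,z)\in Q_s\;:\;\ell_j(x)<m_j\text{ for all }j\in J\}.
\]
This is the same subset of $\bR^2\times\bC$ as $U_{ts}$, and these identifications are transitive.

If $U_{st}$ is nonempty, then $\sum m_j\ge1$, and we may replace $Q_s$ by $Q_m$ in its definition. For $|J|=3$, its closure is the solid torus $T_m\times S^1$. For $|J|=1$ or $2$, it is cut out of $Q_m$ by half-spaces whose boundaries pass through a common interior point of the convex body. By radial projection, its closure is then a ball.

The boundary of $U_{st}$ consists of one \emph{wall} $\{\ell_j=m_j\}$ for each $j\in J$. The $j$-th wall is an annulus lying over a side of $T_m$. At the end where it meets the $k$-th side, there are two possibilities. If $k\in J$, the two walls meet along a \emph{corner circle}. If $k\notin J$, the wall is closed off by a disc $\{|z|\le1\}$ in the $k$-th cap.

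\subsection{The transition functions}
Choose smooth $1$-periodic real functions $\alpha(x_1)$ and $c(x_1)$, with $|c|\le\frac12$, such that
\[
(\alpha,c)=\begin{cases}(0,-\frac12)&\text{within distance $\frac1{10}$ of }\bZ,\\ (2\pi,\frac12)&\text{within distance $\frac1{10}$ of }\frac12+\bZ.\end{cases}
\]
On a line of the third family, the first case occurs near crossings with the first family, and the second case near crossings with the second family. Define
\begin{equation}\label{eq:h}
h_1=\mathrm{Re}\,z,\qquad h_2=\mathrm{Im}\,z,\qquad h_3=\mathrm{Re}\big(e^{-2i\alpha(x_1)}z^2\big)+c(x_1).
\end{equation}
Direct inspection shows:
\begin{itemize}
\item[(H1)] zero is a regular value of $h_j$ on the $j$-th wall;
\item[(H2)] $h_j$ and $h_k$ have no common zero on the corresponding corner circle.
\end{itemize}

On the strips $\mathrm{dist}(\ell_j,\bZ)<2\delta$, choose a periodic vector field $\partial_j$ in the $x$-directions, with
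\[
\partial_j\ell_j=-1,\qquad \partial_jh_j=0,\qquad \partial_j\ell_k=0\ \text{ where }\ \mathrm{dist}(\ell_k,\bZ)<4\delta\quad(k\neq j).
\]
For $j=3$, take $\partial/\partial x_2$ away from the second family of lines, and turn it into $\partial/\partial x_1$ within the region where $(\alpha,c)$ is constant. These vector fields are tangent to every $Q_s$, and they give product collars of the walls. Near a corner circle we also have $\partial_jh_k=0$.

Let $\chi(u)\geq0$ be a cutoff function equal to $1$ for $u\le\delta/2$ and to $0$ for $u\ge\delta$. Let $N$ be a large integer, to be fixed in Section \ref{sec:technical}. For $a\in\bZ$, define a function on $\{\ell_j<a\}$ by
\[
F_j^a=h_j\,\chi(u)\,u^{-N},\qquad u=a-\ell_j .
\]
The transition functions are
\begin{equation}\label{eq:F}
F_{st}=\sum_{j\in J}\big(F_j^{s_j}-F_j^{t_j}\big)=\sum_{j\in J}\epsilon_jh_j\,\chi(u_j)\,u_j^{-N},
\end{equation}
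where $u_j=m_j-\ell_j$ and $\epsilon_j=\mathrm{sign}(t_j-s_j)$. The first expression shows that they form a cocycle.

Suppose that $dF_{st}$ stays bounded along a sequence tending to the boundary of $U_{st}$. If $u_j\to0$, then boundedness of $\partial_jF_{st}$ forces $h_j=0$ at the limit point. At a corner, this contradicts (H2). Elsewhere, (H1) shows that the derivative of $F_{st}$ along the wall is unbounded, which is again a contradiction. So the conditions of Setup \ref{setup} hold.

\subsection{Separability}
Fix $s\neq t$ with $U_{st}\neq\emptyset$, and write $F=F_{st}$. Put $\Psi=\sum_{j\in J}\chi(u_j)u_j^{-N}$ and $R=\{\Psi\le C\}$, with $C$ large. Then $R$ is a copy of the closure of $U_{st}$ with rounded corners, and all critical points of $F$ lie in its interior.

The part of $\partial R$ where $u_j,u_k\le\delta/2$ has coordinates $\theta$ and $\tau=u_j^{-N}/C$. There
\begin{equation}\label{eq:corner}
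F/C=\tau\,\epsilon_jh_j+(1-\tau)\,\epsilon_kh_k,
\end{equation}
and the range of $\tau$ tends to $[0,1]$ as $C\to\infty$. The rest of $\partial R$ consists of graphs over the walls. Over the $j$-th wall, $F/C=\epsilon_jh_j+O(1/C)$ in the $C^1$-norm.

By (H1) and (H2), zero is a regular value of all these limiting functions. So at the critical points of $F|\partial R$, the quantity $|F|/C$ is bounded below by a positive constant independent of $C$. The vector field $\xi=-\frac1N\sum_{j\in J}\chi(u_j)u_j\partial_j$ satisfies $\xi\Psi=\Psi+O(1)$ and $\xi F=F+O(1)$. For large $C$, we conclude:
\begin{equation}\label{eq:star}
\begin{gathered}
\text{at each critical point of $F|\partial R$, the function $F$ is nonzero,}\\
\text{and its outward derivative has the same sign as $F$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:sutures}
Let $\gamma=\{F=0\}\cap\partial R$. If $|J|\le2$, then $\gamma$ is a single circle. If $|J|=3$, then $\gamma$ consists of two parallel circles, each having intersection number $\pm1$ with a meridian of the solid torus $R$.
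\end{lemma}

\begin{proof}
First replace $\alpha$ by $0$. Then $z\mapsto\bar z$ changes the sign of $h_2$ alone, and $z\mapsto-\bar z$ changes the sign of $h_1$ alone. An overall change of sign does not affect $\gamma$. We may therefore assume that all $\epsilon_j=1$.

On the unit circle, $h_1$ vanishes at $\frac\pi2,\frac{3\pi}2$, and $h_2$ vanishes at $0,\pi$. The function $h_3=\cos2\theta+c$ has four zeros $\zeta_1,\dots,\zeta_4$, where $\zeta_i$ lies in the $i$-th open quadrant. These zeros trace out the strands of $\gamma$ along the annuli.

At a corner, the zero set of \eqref{eq:corner} is the graph $\tau=h_k/(h_k-h_j)$ over the set where $h_jh_k\le0$. It therefore joins the two endpoints of each of the following arcs:
\[
\begin{array}{ll}
\text{corner }12: & [\frac\pi2,\pi],\quad[\frac{3\pi}2,2\pi];\\[2pt]
\text{corner }23: & [\zeta_1,\zeta_2],\quad[\pi,\zeta_3],\quad[\zeta_4,2\pi];\\[2pt]
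\text{corner }13: & [\zeta_1,\frac\pi2],\quad[\zeta_2,\zeta_3],\quad[\frac{3\pi}2,\zeta_4].
\end{array}
\]
On a disc in a cap, the zero set of $h_1$ or $h_2$ is a diameter. That of $h_3$ is a hyperbola. In the first cap, where $c=-\frac12$, it joins $\zeta_4$ to $\zeta_1$ and $\zeta_2$ to $\zeta_3$. In the second cap, where $c=\frac12$, it joins $\zeta_1$ to $\zeta_2$ and $\zeta_3$ to $\zeta_4$.

For $J=\{1\}$ and $J=\{2\}$, the two strands clearly form one circle. In the other cases, following the strands gives these cycles:
\[
\begin{array}{ll}
J=\{3\}: & (\zeta_1,\zeta_2,\zeta_3,\zeta_4);\\[2pt]
J=\{1,2\}: & (\frac\pi2,\pi,2\pi,\frac{3\pi}2);\\[2pt]
J=\{2,3\}: & (0,\pi,\zeta_3,\zeta_2,\zeta_1,\zeta_4);\\[2pt]
J=\{1,3\}: & (\frac\pi2,\zeta_1,\zeta_2,\zeta_3,\zeta_4,\frac{3\pi}2);\\[2pt]
J=\{1,2,3\}: & (\frac\pi2,\pi,\zeta_3,\zeta_2,\zeta_1)\ \text{ and }\ (\frac{3\pi}2,2\pi,\zeta_4).
\end{array}
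\]
In the last case, each curve crosses the first wall exactly once, so it winds once around $\partial T_m$. The first curve avoids $\theta=0$ and the second avoids $\theta=\pi$, so neither winds in the $\theta$-direction. Both are meridians, and this holds for all choices of the $\epsilon_j$.

Now restore $\alpha$. The third annulus runs from a crossing with the first family to a crossing with the second, so $\alpha$ has total change $2\pi$ along it. Thus $\gamma$ changes by one Dehn twist along the $\theta$-circle. This preserves the number of components. When $|J|=3$, it turns the two meridians into curves that wind once in the $\theta$-direction, as claimed.
\end{proof}

By \eqref{eq:star}, Lemma \ref{lem:sutures}, and Lemma \ref{lem:extend} below, one can change $F$ on a compact subset of the interior of $R$ so that it has no critical points. The change extends by zero to a smooth function $f$ on $Q_s$. Hence the system is separable.

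\section{Selected technical aspects}\label{sec:technical}

\subsection{Removing critical points}
The two configurations in Lemma \ref{lem:sutures} are product sutured manifolds in the sense of Gabai \cite{gabai}. We use this fact in the following form.

\begin{lemma}\label{lem:extend}
Let $R$ be a three-ball or a solid torus. Let $F$ be a function defined near $\partial R$ that satisfies \eqref{eq:star}, and whose zero set on $\partial R$ is as in Lemma \ref{lem:sutures}. Then the germ of $F$ along $\partial R$ extends to a function on $R$ without critical points.
\end{lemma}

\begin{proof}
Let $\Sigma$ be a disc or an annulus, respectively. Let $\sigma:\Sigma\to[0,1]$ have $\partial\Sigma=\sigma^{-1}(1)$ as a regular level set. We can identify $R$ with $\{(y,\eta)\in\Sigma\times\bR:\sigma(y)+\eta^2\le1\}$ in such a way that $F$ and $F_0=\eta$ have the same sign on $\partial R$. The function $F_0$ has no critical points, and it also satisfies \eqref{eq:star}.

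Condition \eqref{eq:star} provides an outward pointing vector field $\xi$ near $\partial R$ with $\xi F=F$: such fields exist locally, and the conditions are convex. Its flow gives a collar $(-a,0]\times\partial R$ on which $F=e^th$, where $h=F|\partial R$. The same applies to $F_0$. By uniqueness of collars, we may assume that $F_0=e^th_0$ on the same collar.

The quotient $h_0/h$ is smooth and positive. Choose $\varepsilon>0$ with $\varepsilon h_0/h<1$, and a nonincreasing function $\kappa(t)$ equal to $1$ near $-a$ and to $0$ near $0$. The function
\[
e^th\cdot(\varepsilon h_0/h)^{\kappa(t)}
\]
interpolates between $\varepsilon F_0$ and $F$. Where $h\neq0$, its logarithmic $t$-derivative is at least $1$. Where $h=0$, its derivative along $\partial R$ is nonzero. Extend it by $\varepsilon F_0$ over the rest of $R$.
\end{proof}

\subsection{A gradient flow on the sheets}
Let $\mathcal Q$ be the non-Hausdorff manifold obtained by gluing the $Q_s$ along the $U_{st}$. A function, vector field or metric on $\mathcal Q$ is a compatible family of such objects on the $Q_s$.

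From now on, ``wall'' refers to the whole locus $\ell_j\in\bZ$, and $u_j=a-\ell_j$ is the collar coordinate near $\ell_j=a$. Properties (H1) and (H2) hold on all walls and corner circles. Near a wall, $\mathcal Q$ is a product collar in which the half $u_j\le0$ may be doubled: one copy leads to a cap, and the other continues across the plane. The walls cut $\mathcal Q$ into chambers. The closure of each chamber in a sheet is a compact manifold with corners. Modulo $\bZ^2$, there are finitely many chambers, pieces of walls, and corner circles.

\begin{lemma}\label{lem:morse}
There is a $\bZ^2$-invariant Morse function $\rho$ on $\mathcal Q$, and an invariant metric, whose gradient $v$ satisfies
\[
vu_j=-u_j,\qquad vh_j=a_jh_j
\]
near the walls of the $j$-th family, for some smooth functions $a_j$.
\end{lemma}

\begin{proof}
We extend $\rho$ and the metric over the strata in order of dimension, giving the same data to both copies of a doubled wall.

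On each corner circle, take a Morse function that equals $h_j^2$ near the zeros of $h_j$, and $h_k^2$ near the zeros of $h_k$. This is possible by (H2). Extend it to a neighbourhood by subtracting $\frac12(u_j^2+u_k^2)$, and use a product metric.

On each piece of a wall, first extend over the curves $\{h_j=0\}$. Then extend to a product neighbourhood of these curves by adding $h_j^2$, again with a product metric. Then extend generically over the rest of the piece.

Next, extend to the collars by subtracting $\frac12u_j^2$, with the product metric. Finally, extend generically over the chambers.

Near the walls, $v$ is tangent to $\{h_j=0\}$. By (H1), $vh_j$ is divisible by $h_j$ there.
\end{proof}

Let $\kappa(u)$ be a cutoff function equal to $1$ near $0$ and supported in these collars. Put
\[
v_N=\frac1N\Big(v+\frac1N\sum_j\kappa(u_j)\,a_j\,u_j\,\partial_j\Big).
\]
Then $v_N(h_ju_j^{-N})=h_ju_j^{-N}$ near the walls of the $j$-th family. We fix $N$ so large that
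\begin{equation}\label{eq:N}
\|\nabla v_N\|\le\tfrac12,\qquad v_N\rho\ge\tfrac1{2N}|v|^2 .
\end{equation}
The second inequality can be achieved because $|v|^2\geq u_j^2$ in the collars. In particular, $v_N$ has the same zeros as $v$.

\subsection{The Weinstein structure}
The function $F_j^{s_j}-v_NF_j^{s_j}$ vanishes near the wall $\ell_j=s_j$, so it extends by zero to a smooth function on $Q_s$. Let $g_s$ be the sum of these three functions. By \eqref{eq:F}, we have $g_s-g_t=F_{st}-v_NF_{st}$ on $U_{st}$. This is exactly the condition for the forms
\[
\lambda_s=p\,dq-d\langle p,v_N\rangle+dg_s
\]
to agree under the gluing $p_t=p_s+dF_{st}$. They define an invariant primitive of the symplectic form of $X$. In each chart, the Liouville field $Z$ is
\[
\dot q=v_N,\qquad \dot p=p-p\cdot\partial_q v_N+dg_s .
\]
It is complete on every chart. The cotangent fibres form an invariant Lagrangian distribution. It is oriented, because the orientations of the $Q_s$ as boundaries agree on overlaps. So $c_1=0$ for both $M$ and $X_k$.

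By \eqref{eq:N}, we have $Z|p|^2\ge|p|^2-2|p|\,|dg_s|$. The $|dg_s|$ are uniformly bounded, so there is a $p_{\max}$ such that $Z|p|^2\geq\frac12|p|^2$ wherever $|p|\ge p_{\max}$, in every chart. Let $K\subset M$ be the image of the union of the disc bundles $\{|p|\le p_{\max}\}$.

Over a compact subset of $\bR^2$, only finitely many different charts occur. Indeed, an index $s_j$ has no effect there once it is sufficiently large, and $Q_s$ misses that region if $s_j$ is sufficiently negative. Hence $K$ is compact. The backward flow maps $K$ into its interior, and every backward orbit enters $K$. Smoothing the first entry time therefore gives a compact hypersurface transverse to $Z$. It bounds a Liouville domain $D$ whose completion is $M$.

It remains to find a Lyapunov function. Pull $\rho$ back to $M$. By \eqref{eq:N}, $Z\rho\ge0$, with equality only on the cotangent fibres over the finitely many zeros $q_0$ of $v$ in $\mathcal Q/\bZ^2$. These fibres are closed and disjoint. On each of them, $Z$ is an expanding affine vector field with a single zero $p_0$.

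Choose a function $\varphi_0$ that equals $|p-p_0|^2$, in local coordinates, near the intersection of each such fibre with $D$. In that region,
\[
Z\varphi_0\ge c_0|p-p_0|^2-C_0|q-q_0|^2,\qquad Z\rho\ge c_0|q-q_0|^2
\]
for some positive constants $c_0$ and $C_0$. Put $\varphi=C'\rho+\varphi_0$, with $C'$ large. Then $Z\varphi$ is positive on $D$ away from the zeros of $Z$. Near each zero, it is bounded below by a positive multiple of the squared distance. So $\varphi$ is Morse, and $Z$ is gradient-like for it. Extend $\varphi$ to an exhausting function that increases along the flow lines outside $D$. This proves Proposition \ref{prop:main}(ii).

The open subset $X_k\subset X$ is a finite union of charts, each invariant under $Z$, so the same argument applies to it. Its image in $\bR^2$ has diameter $O(k)$, and $Z$ has a bounded number of zeros over each unit square. This proves (iii), and completes the proof of Proposition \ref{prop:main}. \qed

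\section{Analogies}\label{sec:analogies}

Nothing in this section is used in the proofs.

\subsection{Topology}
The space $\mathcal Q$ resembles a train track, with the spheres $Q_s$ playing the role of the curves it carries. Weinstein manifolds assembled from cotangent bundles are studied in general in \cite{aen}. The quadratic function in \eqref{eq:h} matters. With three linear functions, one of the four sign patterns $\pm(\epsilon_1,\epsilon_2,\epsilon_3)$ winds one turn differently from the others, so that no single twist $\alpha$ serves all four.

Lemma \ref{lem:spread} separates Lagrangians by their momentum in an auxiliary direction. Related devices are the irrational translations in \cite{ksw}, and the separation of sheets by momentum in the counterexample to the nearby Lagrangian conjecture \cite{openai}. The factor $B$ that the lemma introduces is what prevents Theorem \ref{th:unbounded} from reaching homology spheres.

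\subsection{Algebraic geometry}
Under mirror symmetry, $\Delta b$ corresponds to the divergence of a vector field. A dilation has divergence $1$, whereas Theorem \ref{th:ideal} asks only that the divergences of all vector fields have no common zero.

Triangles of growing size wrapped around a two-torus represent the line bundles $\mathcal O(k)$ on $\bC P^2$ in the coherent-constructible correspondence \cite{fltz}, and that picture suggested our sheets. In that setting the boundary condition has a constant sign along each side, and a small triangle inside a large one contributes a nonzero morphism. The sign-changing functions \eqref{eq:h} remove those contributions.

\end{document}
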